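\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Large deviations from the circular law]{Circular law, Large deviations and Logarithmic energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The eigenvalues of an $n\times n$ matrix of independent random signs, scaled by
$n^{-1/2}$, fill the unit disk. We show that they instead fill a prescribed,
suitably normalized domain close to the disk with probability
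$\exp(-n^2I+o(n^2))$, and we express $I$ through the logarithmic energy of the
domain. We also find the exact large deviation rates near the semicircle law,
for Wigner matrices and for singular values, under any bounded symmetric
distribution of the entries. The proofs rest on a comparison theorem: under a
small spectral tilt of order $n^2$, the distribution of the entries matters only
through their empirical covariance.
\end{abstract}

\maketitle

\section{Introduction}

Let $X_{jk}$, $j,k\ge1$, be i.i.d.\ real random variables whose law $p$ has mean
zero and variance one. Put $X_n=n^{-1/2}(X_{jk})_{j,k\le n}$, and let $W_n$ be the
symmetric matrix that agrees with $X_n$ on and above the diagonal. For an
$n\times n$ matrix $M$ with eigenvalues $\lambda_j$ and singular values
$s_1\ge\dots\ge s_n$, write
\begin{equation}
\mu_M=\frac1n\sum_{j=1}^n\delta_{\lambda_j},\qquad
\nu_M=\frac1{2n}\sum_{j=1}^n(\delta_{s_j}+\delta_{-s_j}).
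\end{equation}
Both $\mu_{W_n}$ and $\nu_{X_n}$ tend to the semicircle law $\sigma$ on $[-2,2]$,
and $\mu_{X_n}$ tends to the {\it circular law}. Bai \cite{bai} proved the latter
under density and moment conditions. Pan and Zhou \cite{pz} proved it under a
fourth moment alone, using logarithmic potentials and the smallest singular
value, and Tao and Vu \cite{tv} proved it in general.

It is then natural to ask how likely the spectrum is to take another shape. For
sign matrices, some rare events of probability $e^{-O(n)}$ are now understood
precisely; see \cite{hsw} for singularity and \cite{hc} for the Spielman--Teng
conjecture discussed in \cite{pz}. A change in the whole spectral distribution
belongs to the scale $e^{-cn^2}$. Finding the constant $c$ for bounded entries is
a long-standing problem, already for symmetric sign matrices; see the survey
\cite{gui}. Four lines of work bear on it.

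1. {\it Joint densities.} For Gaussian entries the eigenvalues have an explicit
density. This gives large deviation principles of speed $n^2$ for $\mu_{W_n}$
(Ben Arous and Guionnet \cite{bg}), for $\nu_{X_n}$ (Hiai and Petz \cite{hp}) and
for $\mu_{X_n}$ (Ben Arous and Zeitouni \cite{bz}). The rates involve the
logarithmic energy $-\Sigma(\mu)$, where
$$
\Sigma(\mu)=\iint\log|u-v|\,d\mu(u)\,d\mu(v).
$$
No such density is available for other i.i.d.\ entries.

2. {\it Concentration of measure.} For Hermitian matrices with bounded entries,
Guionnet and Zeitouni \cite{gz} obtained upper bounds of the form $e^{-cn^2}$.
The method does not identify the constant.

3. {\it Sparse or low rank changes of the matrix.} Exact rates are known when the
deviation is caused by a few large entries (Bordenave and Caputo \cite{bcap}, for
tails heavier than Gaussian), or when it concerns a few outlying eigenvalues
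(Chatterjee and Varadhan \cite{cv}, Guionnet and Husson \cite{gh}). The events
considered here involve all the entries and all the eigenvalues.

4. {\it Diagram expansions.} Cugliandolo, Kurchan, Parisi and Ritort \cite{ckpr},
and later Hartnoll, Mazenc and Shi \cite{hms}, argued that at high temperature a
matrix model with $\pm1$ entries has the free energy of the model whose entries
lie on a sphere. This is a prediction from physics, and we know of no proof.

In this paper we prove a general form of that prediction and deduce exact rates.
Let $d_2$ be the quadratic Wasserstein distance. We say that random measures
$\varpi_n$ {\it have rate $I$ at $\mu$} if
$$
\lim_{\delta\downarrow0}\ \limsup_{n\to\infty}
\Big|\frac1{n^2}\log P\big(d_2(\varpi_n,\mu)<\delta\big)+I\Big|=0 .
$$

\begin{theorem}\label{circ}
There is an absolute constant $\e>0$ with the following property. Let $p$ be
uniform on $\{-1,1\}$. Let $\psi(w)=rw+\sum_{j\ge0}a_jw^{-j}$ have real
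coefficients with $|r-1|\le\e$ and $|a_j|\le\e^{j+1}$. Let $\Omega$ be the domain
bounded by $\psi(\{|w|=1\})$, let $|\Omega|$ be its area, and let $\mu$ be the
uniform distribution on $\Omega$. Suppose that
\begin{equation}\label{norm}
\int z\,d\mu=0,\qquad \int|z|^2d\mu+\frac{|\Omega|}{2\pi}=1,
\end{equation}
and put $\tau=\int z^2d\mu$. Then $\mu_{X_n}$ has at $\mu$ the rate
\begin{equation}\label{ratecirc}
\begin{split}
I={}&-\frac12\Sigma(\mu)-\frac18-\frac14\log\frac{|\Omega|}{\pi}\\
&+\frac{(2+\tau)\log(1+\tau)+(2-\tau)\log(1-\tau)}4 .
\end{split}
\end{equation}
\end{theorem}

\begin{remark}
Condition (\ref{norm}) fixes the position and size of $\Omega$ and leaves its
shape free. For the ellipse with semi-axes $1\pm\tau$, (\ref{ratecirc}) equals
$\frac14\{(1+\tau)\log(1+\tau)+(1-\tau)\log(1-\tau)\}$. This is the cost of giving
the pairs $(X_{jk},X_{kj})$ correlation $\tau$.
\end{remark}

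For Hermitian spectra we can treat all small smooth deformations.

\begin{theorem}\label{wig}
Let $p$ be symmetric and supported in $[-R,R]$. There is $\e=\e(R)>0$ with the
following property. Let $\mu$ be the image of $\sigma$ under a map $\Phi$ with
$\|\Phi-\mathrm{id}\|_{C^7[-2,2]}\le\e$. Suppose that $\mu$ has mean zero and
variance $s$, and that for some $\beta\in\R$ the law
$p_\beta\propto e^{\beta u^2}p(du)$ has variance $s$. Then $\mu_{W_n}$ has at $\mu$
the rate
\begin{equation}\label{ratewig}
I=-\frac12\Sigma(\mu)-\frac18+\frac14\log s+\frac12D(p_\beta|p),
\end{equation}
where $D$ is relative entropy. If $\mu$ is symmetric, then $\nu_{X_n}$ has rate
$2I$ at $\mu$.
\end{theorem}

\begin{remark}
When $s=1$, (\ref{ratewig}) is exactly the Gaussian rate, whatever $p$ is. For
signs, $s=1$ is the only case, and $d_2$ may be replaced by any metric for weak
convergence, because the second moments of $\mu_{W_n}$ and $\nu_{X_n}$ equal one.
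For any other $p$, all $s$ near $1$ are allowed.
\end{remark}

\begin{remark}
These results are local, and we do not obtain a full large deviation principle.
Some restriction on $\mu$ is necessary for (\ref{ratewig}) to hold. Repeating the
rows and columns of a sign matrix in pairs has probability at least $2^{-n^2}$,
and it produces an atom, so that $\Sigma(\mu)=-\infty$. Also, Theorem \ref{circ}
does not cover measures of nonconstant density.
\end{remark}

Both theorems come from a comparison with Gaussian entries. We state it in a form
that covers real and complex matrices, Hermitian or not, and several matrices at
once. Fix integers $d,\ell$ and an orthogonal involution $\iota$ of $\R^d$. An
{\it array} is a family $x=(x_{jk})_{j\ne k\le n}$ in $\R^d$ with
$x_{kj}=\iota x_{jk}$. Put $N=n(n-1)/2$ and
$$
T(u)=\tfrac12(uu^T+\iota uu^T\iota),\qquad S(x)=\frac1N\sum_{j<k}T(x_{jk}).
$$
These lie in the space $\mathcal S$ of symmetric matrices commuting with $\iota$,
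which carries the Hilbert--Schmidt norm $|\cdot|$.

\begin{definition}
A pencil is a Hermitian $n\ell\times n\ell$ matrix $L(x)$ with diagonal blocks
$A^0$ and off-diagonal blocks $n^{-1/2}A(x_{jk})$. Here $A^0$ is a Hermitian
$\ell\times\ell$ matrix and $A$ is real linear, with $A(\iota u)=A(u)^*$ and
$\|A(u)\|\le|u|$. A statistic $F$ has size at most $\e$ if it is a limit,
uniformly in $n$ and $x$, of finite sums
\begin{equation}\label{F}
c_0+\frac1n\Re\sum_\alpha c_\alpha\tr\log\big(L_\alpha(x)+i\eta_\alpha\big),
\qquad \sum_\alpha|c_\alpha|\eta_\alpha^{-4}\le\e,
\end{equation}
where $c_0\in\R$, $c_\alpha\in\C$, $\eta_\alpha\in(0,1]$ and the coefficients of
the pencils $L_\alpha$ do not depend on $n$.
\end{definition}

\begin{remark}\label{HS}
If a real $f\in C^6$ is supported in a fixed bounded interval, then
$n^{-1}\tr f(L(x))$ has size at most $C\|f\|_{C^6}$. Indeed, $f'$ has a compactly
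supported almost analytic extension $\tilde f$, vanishing for $|\Im\zeta|>1$, with
$|\bar\partial\tilde f|\le C\|f\|_{C^6}|\Im\zeta|^4$. Integrating the
Helffer--Sj\"ostrand formula for $f'$ gives
$$
f(t)=\mathrm{const}+\frac2\pi\Re\int_{\Im\zeta<0}
\bar\partial\tilde f(\zeta)\log(t-\zeta)\,d^2\zeta .
$$
The $\zeta$-derivative of the logarithm is at most $|\Im\zeta|^{-1}$, so this
integral can be discretized uniformly in $t$.
\end{remark}

For a centered $\iota$-invariant law $q$ with covariance $\Gamma$, let $E_q$ refer
to independent $x_{jk}$, $j<k$, of law $q$. Let $\gamma_\Gamma=N(0,\Gamma)$ and
$$
Z_n(q,F,a)=E_q\exp\big(n^2F(x)-aN|S(x)-\Gamma|\big).
$$
The second term in the exponent holds the empirical covariance near $\Gamma$.

\begin{theorem}\label{comp}
For $R\ge1$ there is $c_*=c_*(R,d,\ell)>0$ with the following property. Let $q$ be
supported in $\{|u|\le R\}$ and invariant under $\iota$ and $u\mapsto-u$, with
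invertible covariance $\Gamma$. If $0<a\le c_*$ and $F$ has size at most $c_*a$,
then
$$
\log Z_n(q,F,a)=\log Z_n(\gamma_\Gamma,F,a)+o(n^2).
$$
\end{theorem}

\begin{corollary}\label{sph}
Let $p$ be uniform on $\{-1,1\}$. Let $W_n'$ be symmetric with zero diagonal and
uniformly distributed on the sphere $\tr(W_n')^2=n-1$. For compactly supported
$f\in C^6$ and $|\lambda|\le\lambda_0(f)$,
$$
\log Ee^{\lambda n\tr f(W_n)}=\log Ee^{\lambda n\tr f(W_n')}+o(n^2).
$$
\end{corollary}

Changing one entry can change $n^2F$ by a quantity of order one, so the usual
replacement argument by Taylor expansion does not prove Theorem \ref{comp}. We
use instead the cavity method from spin glass theory. It shows that the other
entries act on a given one through an asymptotically Gaussian field. After this
field is integrated out, the law of the entry has only been multiplied by the
exponential of a quadratic form, and the constraint on $S$ removes that factor.

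Theorem \ref{comp} and Corollary \ref{sph} are proved in Section 2, and Theorems
\ref{circ} and \ref{wig} in Section 3.

\section{Comparison of exponential moments}

In this section $c,C$ are positive constants depending only on $R,d,\ell$, unless
a subscript shows a further dependence. For $0\le t\le\pi/2$ let $q_t$ be the law
of $\xi\cos t+g\sin t$, where $\xi\sim q$ and $g\sim\gamma_\Gamma$ are independent.
Every $q_t$ has covariance $\Gamma$ and the symmetries of $q$.

\subsection{Quadratic and bilinear forms}

Put $b=1/(40R^2)$. For a symmetric matrix $J$ on $(\R^d)^m$ with $\|J\|\le2b$, let
$\pi_J$ be the probability measure proportional to
$e^{y^TJy}q_t^{\otimes m}(dy)$. It is centered, by symmetry. The next proof uses
the decomposition of Bauerschmidt and Bodineau \cite{bb}.

\begin{lemma}\label{row}
Let $y\sim\pi_J$ and let $A$ be real symmetric.

(1) $\|\Cov y\|\le C$ and $\Var(y^TAy)\le C\|A\|_{HS}^2$.

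(2) If $t>0$, then $\Var f(y)\le C_{t,q}E|\nabla f(y)|^2$ for smooth $f$.

(3) If $\|J\|\le b$, $m\le4n$ and $\|A\|\le1$, then $\Delta=y^TAy-Ey^TAy$ satisfies
$Ee^{c\chi(\Delta)}\le C$, where $\chi(u)=\min(u^2/n,|u|)$.
\end{lemma}

\begin{proof}
The matrix $H=2J+6bI$ has spectrum in $[2b,10b]$. The law $\pi_J$ is the first
marginal of the measure proportional to
$$
\exp\big(h\cdot y-\tfrac12h^TH^{-1}h-3b|y|^2\big)\,q_t^{\otimes m}(dy)\,dh .
$$
Given $h$, the $m$ blocks of $y$ are independent. Completing the square shows
that each block is, up to a translation, an independent sum $\xi'+g'$. Here
$|\xi'|\le R$, and $g'$ is centered Gaussian with covariance
$\Gamma_t(I+6b\Gamma_t)^{-1}$, where $\Gamma_t=\Gamma\sin^2t$. In particular
$\|\Cov(y|h)\|\le2R^2$.

Minus the logarithm of the density of $h$ has Hessian
$H^{-1}-\Cov(y|h)\ge2R^2I$. Moreover
$$
|\nabla_hE(f|h)|^2=|\Cov(f,y|h)|^2\le2R^2\Var(f|h).
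$$
The Brascamp--Lieb inequality for $h$ therefore gives
\begin{equation}\label{two}
\Var f\le2E\Var(f|h).
\end{equation}
Linear $f$ give the covariance bound. Conditional independence and bounded fourth
central moments give $\Var(y^TAy|h)\le C(\|A\|_{HS}^2+|AE(y|h)|^2)$. The mean of the
last term is at most $E|Ay|^2\le C\|A\|_{HS}^2$. This proves (1).

For (2), let $N_u$ be the law of $u+g'$. For $|u|,|u'|\le R$, Cauchy--Schwarz gives
$$
\Big|\int f\,dN_{u'}-\int f\,dN_u\Big|^2
\le\Var_{N_u}(f)\int\Big(\frac{dN_{u'}}{dN_u}\Big)^2dN_u\le C_{t,q}\Var_{N_u}(f).
$$
With the Gaussian Poincar\'e inequality this yields a Poincar\'e inequality for
$\xi'+g'$, uniformly in $h$. Tensorize it and apply (\ref{two}).

For (3), the second derivative of $\log Ee^{\lambda\Delta}$ is the variance of
$y^TAy$ under $\pi_{J+\lambda A}$. So $Ee^{\lambda\Delta}\le e^{Cn\lambda^2}$ for
$|\lambda|\le b$, and hence $P(|\Delta|\ge u)\le2e^{-c\chi(u)}$.
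\end{proof}

The following central limit theorem is related to that of Jiang, Lee and Vempala
\cite{jlv} for inner products of log-concave vectors. Its proof uses the Stein
kernel of Courtade, Fathi and Pananjady \cite{cfp}.

\begin{lemma}\label{clt}
Let $y^1,\dots,y^4$ be i.i.d.\ centered vectors of dimension at most $dn$, with
all moments finite, covariance $\Theta$, and Poincar\'e constant bounded in $n$.
Let $A_{jk}$ be real matrices of bounded norm, and let $u_j$ be complex functions
with $|u_j|\le1$. Then
\begin{multline*}
E\Big[\prod_ju_j(y^j)\exp\Big(\frac i{\sqrt n}\sum_{j<k}(y^j)^TA_{jk}y^k\Big)\Big]\\
=\prod_jEu_j(y^j)\,\exp\Big(-\frac1{2n}\sum_{j<k}\tr(A_{jk}\Theta A_{jk}^T\Theta)\Big)+o(1).
\end{multline*}
\end{lemma}

\begin{proof}
Let $x,y$ be independent centered vectors of dimension $O(n)$, with finite moments
and bounded Poincar\'e constants. Their covariances are bounded, and a quadratic
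form with matrix $M$ in either of them has variance $O(\|M\|_{HS}^2)$. Let
$\|A\|=O(1)$ and put
$$
v=Ay/\sqrt n,\qquad V=Evv^T,\qquad \varsigma=Ex^TVx.
$$
Then $\|V\|=O(1/n)$. We first show that, for $|u|\le1$,
\begin{equation}\label{ann}
E[u(y)e^{ix\cdot v}]=e^{-\varsigma/2}Eu(y)+O(n^{-1/2}).
\end{equation}

The functional $f\mapsto Ex_lf(x)$ is $O(\|\nabla f\|_{L^2})$. By the Riesz
theorem there is a matrix function $\Lambda(x)$ with
$E[xf(x)]=E[\Lambda\nabla f]$ and $E\|\Lambda\|_{HS}^2=O(n)$. For
$\phi(s)=E[u(y)e^{isx\cdot v}]$ and $0\le s\le1$ we get
$$
\phi'(s)=-sE[u\,v^T\Lambda v\,e^{isx\cdot v}]
=-sE[u\tr(\Lambda V)e^{isx\cdot v}]+O(n^{-1/2}),
$$
since $\Var(v^T\Lambda v|x)=O(\|\Lambda\|_{HS}^2/n^2)$. A second integration by
parts gives
$$
E[u\,x^TVx\,e^{isx\cdot v}]
=E\big[u\big(\tr(\Lambda V)+is(Vx)^T\Lambda v\big)e^{isx\cdot v}\big].
$$
Conditioning on $x$, we find
$E|(Vx)^T\Lambda v|=O(n^{-3/2})E(\|\Lambda\|_{HS}|x|)=O(n^{-1/2})$. Also
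$\Var(x^TVx)=O(1/n)$. Thus $\phi'(s)=-s\varsigma\phi(s)+O(n^{-1/2})$, which gives
(\ref{ann}).

Let $y'$ be an independent copy of $y$. Apply (\ref{ann}) also to the vector
$(y,y')$, the matrix $(A,-A)$ and the weight $u(y)\overline{u(y')}$. Expanding the
square, we obtain
$$
E\Big|E\big(u(y)e^{ix\cdot v}\,\big|\,x\big)-e^{-\varsigma/2}Eu(y)\Big|^2=O(n^{-1/2}).
$$
Use this with $x=(y^1,y^2,y^3)$ and $y=y^4$ to integrate out $y^4$. Then integrate
out $y^3$ and $y^2$ in the same way.
\end{proof}

\subsection{The conditional law of an entry}

Let $F$ be a finite sum (\ref{F}). Fix $\delta>0$ and put
$\rho(v)=a(|v|^2+\delta^2)^{1/2}$ for $v\in\mathcal S$. This function is convex,
its gradient is bounded by $a$, and its Hessian by $a/\delta$. Let $Q$ be the law
on arrays proportional to
\begin{equation}\label{Q}
\exp\big(n^2F-N\rho(S-\Gamma)\big)\,dq_t^{\otimes N}.
\end{equation}
It is invariant under permutations of $\{1,\dots,n\}$. Put
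$$
B=(x_{jk})_{j,k\ge5},\qquad S_B=\frac1N\sum_{5\le j<k}T(x_{jk}),\qquad
\theta_B=\nabla\rho(S_B-\Gamma).
$$
For $\theta\in\mathcal S$ with $|\theta|\le b$, let
$q_t^\theta\propto e^{u^T\theta u}q_t(du)$.

\begin{lemma}\label{cav}
There are $c_1,C_1>0$, depending only on $R,d,\ell$, such that the following
holds when $a,\e\le c_1$.

(1) $E_Q(|x_{12}|^4\,|\,B)\le C_\delta$ for all $n,t,B$.

(2) Fix $t>0$. Every sequence of values $B_n$ of $B$, with $n\to\infty$, has a
subsequence along which $\theta_{B_n}\to\theta_0$ and the conditional law of
$(x_{12},x_{34})$ converges, weakly and with all moments, to
$q_t^\theta\otimes q_t^\theta$. Here $\theta\in\mathcal S$ and
$|\theta+\theta_0|\le C_1\e$.
\end{lemma}

\begin{proof}
Given $B$, the remaining variables are the rows $y^j=(x_{jl})_{l\ge5}$, $j\le4$,
and the six entries $z=(x_{jk})_{j<k\le4}$.

{\it Step 1. The Schur complement.} Let $G_\alpha$ be the inverse of the submatrix
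of $L_\alpha+i\eta_\alpha$ with block indices at least $5$. Define
$$
w_\alpha(y,y')=\frac1n\sum_{l,m\ge5}A_\alpha(y_l)(G_\alpha)_{lm}A_\alpha(y'_m)^* .
$$
Then $\|w_\alpha(y,y')\|\le|y||y'|/(n\eta_\alpha)$ and $\Im w_\alpha(y,y)\le0$, where
$\Im M=(M-M^*)/2i$. The Schur complement $M_\alpha$ is a $4\ell\times4\ell$ matrix
with blocks
\begin{align*}
(M_\alpha)_{jj}&=A_\alpha^0+i\eta_\alpha-w_\alpha(y^j,y^j),\\
(M_\alpha)_{jk}&=n^{-1/2}A_\alpha(x_{jk})-w_\alpha(y^j,y^k)\qquad(j\ne k).
\end{align*}
It lies in the convex set $\{\Im M\ge\eta_\alpha\}$. On this set $\tr\log M$ is
analytic and $\|M^{-1}\|\le1/\eta_\alpha$. Up to a function of $B$,
$$
n^2F=n\Re\sum_\alpha c_\alpha\tr\log M_\alpha .
$$
The branches of the logarithms agree, as one sees by shrinking the rows $y^j$ to
zero.

{\it Step 2. A reference measure.} For $\|J\|\le b$ put
$\bar M_\alpha=A_\alpha^0+i\eta_\alpha-E_{\pi_J}w_\alpha(y,y)$. Define a symmetric
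matrix $J'$ by
$$
y^TJ'y=-n\Re\sum_\alpha c_\alpha\tr\big(\bar M_\alpha^{-1}w_\alpha(y,y)\big)
-\sum_{l\ge5}y_l^T\theta_By_l .
$$
Since $\Im\bar M_\alpha\ge\eta_\alpha$, we have $\|J'\|\le\ell\e+a\le b$ for small
$c_1$. By Brouwer's theorem we may choose $J$ with $J'=J$. Let
$\Pi=\pi_J^{\otimes4}\otimes q_t^{\otimes6}$ and
$\mathcal E_\alpha=M_\alpha-I_4\otimes\bar M_\alpha$.

Expand $n^2F$ to first order at the matrices $I_4\otimes\bar M_\alpha$, and call the
remainder $\mathcal R$. Expand $N\rho(S-\Gamma)$ to first order at $S_B$, and call
the remainder $\mathcal R_0$. By the choice of $J$, the first order terms
containing the rows are absorbed in $\Pi$. So the conditional law under $Q$ has a
density with respect to $\Pi$ proportional to
\begin{equation}\label{dens}
\exp\Big(\mathcal R-\sum_{j<k\le4}x_{jk}^T\theta_Bx_{jk}-\mathcal R_0\Big).
\end{equation}

{\it Step 3. Integrability.} Put $U=N(S-S_B)$. As a function of $U$,
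$$
0\le\mathcal R_0\le\frac{a|U|^2}{2\delta N},\qquad
|\nabla\mathcal R_0|\le\frac{a|U|}{\delta N}.
$$
By Lemma \ref{row}(1), $|E_\Pi U|\le Cn$ and $E_\Pi|U-E_\Pi U|^2\le Cn$. Hence
$E_\Pi\mathcal R_0\le C_\delta$, and $\mathcal R_0$ differs from a bounded constant
by $o(1)$ in $\Pi$-probability.

The bounds on the first two derivatives of $\tr\log$ give
$$
|\mathcal R|\le Cn\sum_\alpha|c_\alpha|
\min\Big(\frac{\|\mathcal E_\alpha\|^2}{\eta_\alpha^2},
\frac{\|\mathcal E_\alpha\|}{\eta_\alpha}\Big)
\le C\sum_\alpha|c_\alpha|\eta_\alpha^{-4}\chi\big(n\eta_\alpha\|\mathcal E_\alpha\|\big).
$$
The real and imaginary parts of the entries of $n\eta_\alpha\mathcal E_\alpha$ have
the form $\Delta_{\alpha,i}+O(\sqrt n|z|)$, where $\Delta_{\alpha,i}$ is a centered
quadratic form of norm at most one in $(y^1,\dots,y^4)$. Therefore
$$
|\mathcal R|\le C\e|z|^2+C\sum_\alpha|c_\alpha|\eta_\alpha^{-4}
\sum_{i\le32\ell^2}\chi(\Delta_{\alpha,i}).
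$$
Lemma \ref{row}(3) applies to $\pi_J^{\otimes4}$, and the weights
$|c_\alpha|\eta_\alpha^{-4}$ have sum at most $\e$. By convexity of the exponential,
$E_\Pi\exp(2|\mathcal R|+2a|z|^2)\le C$ for small $c_1$. So (\ref{dens}) is bounded
in $L^2(\Pi)$. Its mean is at least $e^{-C_\delta}$ by Jensen's inequality. This
proves (1), and it gives the uniform integrability needed below.

{\it Step 4. The limit.} The matrices $\sqrt n\,\mathcal E_\alpha$ are tight under
$\Pi$. So $\mathcal R$ equals its second order term up to $o(1)$ in probability.
The base point is block diagonal, and hence this term is
$$
-\frac n2\Re\sum_\alpha c_\alpha\sum_{j,k\le4}
\tr\big(\bar M_\alpha^{-1}(\mathcal E_\alpha)_{jk}\bar M_\alpha^{-1}(\mathcal E_\alpha)_{kj}\big)
=\sum_j\mathcal D(y^j)+\sum_{j<k}\mathcal Q(x_{jk},Y^{jk}).
$$
Here $\mathcal D(y^j)$ collects the terms with $k=j$. The vector $Y^{jk}$ consists
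of the matrices $Y_\alpha=\sqrt n\,w_\alpha(y^j,y^k)$ and
$Y'_\alpha=\sqrt n\,w_\alpha(y^k,y^j)$, and
$$
\mathcal Q(u,Y)=-\Re\sum_\alpha c_\alpha\tr\big(\bar M_\alpha^{-1}(A_\alpha(u)-Y_\alpha)
\bar M_\alpha^{-1}(A_\alpha(u)^*-Y'_\alpha)\big).
$$

Pass to a subsequence along which $\theta_{B_n}$, the matrices $\bar M_\alpha^{-1}$,
the covariance of $Y^{12}$, and the laws of $\mathcal D(y^1)$ and $\mathcal R_0$
converge. By Lemma \ref{row}(2) and Lemma \ref{clt}, the variables
$\mathcal D(y^j)$ and $Y^{jk}$ converge jointly to independent variables, and each
$Y^{jk}$ converges to the same centered Gaussian vector $Y$. All of them are
independent of $z$ under $\Pi$. By (\ref{dens}) and Step 3, the conditional law of
$z$ converges to that of six independent vectors, each with law proportional to
$$
e^{-u^T\theta_0u}\,E\big[e^{\mathcal Q(u,Y)}\big]\,q_t(du).
$$

We have $|\mathcal Q(u,Y)|\le C\e|u|^2+\mathcal W$, where
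$$
\mathcal W=C\sum_\alpha|c_\alpha|\eta_\alpha^{-2}
\big(\|Y_\alpha\|_{HS}^2+\|Y'_\alpha\|_{HS}^2\big).
$$
By Lemma \ref{row}(1), $E\mathcal W\le C\e\le1/4$. As $\mathcal W$ is a nonnegative
quadratic form in a Gaussian vector, $Ee^{\mathcal W}<\infty$. So the Gaussian
integral $Ee^{\mathcal Q(u,Y)}$ is finite, and it equals a constant times
$e^{u^T\theta_1u}$ for a symmetric matrix $\theta_1$. It lies between
$e^{-C\e|u|^2}Ee^{-\mathcal W}$ and $e^{C\e|u|^2}Ee^{\mathcal W}$ for all $u$, which
forces $|\theta_1|\le C_1\e$. Put $\theta=\theta_1-\theta_0$. Exchanging the indices
$1$ and $2$ shows that the limit law is $\iota$-invariant. Since $q_t$ has full
support, $\theta\in\mathcal S$.
\end{proof}

\subsection{Proof of Theorem \ref{comp}}

Take $c_*=\min(c_1,b/2,1/(2C_1))$ and $\e=c_*a$. We may assume that $F$ is a finite
sum. Fix $t_0>0$ and $\delta>0$. For $t\in[t_0,\pi/2]$ the law $q_t$ has a positive
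density. Let $\omega_t$ be the $t$-derivative of its logarithm. Then
$|\omega_t(u)|\le C_{t_0,q}(1+|u|^2)$ and $\int\omega_t\,dq_t=0$. The total mass
$\mathcal Z_n(t)$ of (\ref{Q}) satisfies
\begin{equation}\label{der}
\frac1N\frac d{dt}\log\mathcal Z_n(t)=E_Q\,\omega_t(x_{12}).
\end{equation}
We show that this is small for each fixed $t$.

Since $\sum_{j<k}(T(x_{jk})-S)=0$, permutation invariance and Lemma \ref{cav}(1)
give $E_Q\langle T(x_{12})-S,T(x_{34})-S\rangle\to0$. The same holds with $S_B$ in
place of $S$, because $E_Q|S-S_B|^2\to0$. Given $B$, the matrices $T(x_{12})$ and
$T(x_{34})$ have the same mean $m_B$. By Lemma \ref{cav}(2) their conditional
covariance tends to zero uniformly in $B$. Therefore
\begin{equation}\label{cons}
E_Q|m_B-S_B|^2\to0 .
\end{equation}

Take any sequence $B_n$ with $m_{B_n}-S_{B_n}\to0$, and a subsequence as in Lemma
\ref{cav}(2). Put $v=\int T\,dq_t^\theta-\Gamma$. Then $S_{B_n}-\Gamma\to v$, and so
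$\theta_0=\nabla\rho(v)$. As $C_1\e\le a/2$,
$$
0\le D(q_t^\theta|q_t)+D(q_t|q_t^\theta)=\langle\theta,v\rangle
\le\frac a2|v|-\frac{a|v|^2}{(|v|^2+\delta^2)^{1/2}} .
$$
This forces $|v|\le\delta$, and then $D(q_t^\theta|q_t)\le a\delta$. The inequalities
of Pinsker and Cauchy--Schwarz give
$|\int\omega_t\,dq_t^\theta|\le C_{t_0,q}\delta^{1/4}$. Together with (\ref{cons})
and Lemma \ref{cav}(1), this yields
$$
\limsup_n|E_Q\,\omega_t(x_{12})|\le C_{t_0,q}\delta^{1/4}.
$$
By Lemma \ref{cav}(1), (\ref{der}) is bounded uniformly in $n$ and $t\ge t_0$, so
we may integrate this estimate. Replacing $\rho(v)$ by $a|v|$ changes
$N^{-1}\log\mathcal Z_n(t)$ by at most $a\delta$. Letting $\delta\to0$, we obtain
$$
\log Z_n(q_{t_0},F,a)=\log Z_n(\gamma_\Gamma,F,a)+o(n^2).
$$

It remains to let $t_0\to0$. Write $|x|^2=\sum_{j<k}|x_{jk}|^2$ for an array. Then
$$
n^2|F(x)-F(x')|\le Cn|x-x'|,\qquad N|S(x)-S(x')|\le|x-x'|(|x|+|x'|).
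$$
Let $\xi$ and $g$ be independent arrays with entry laws $q$ and $\gamma_\Gamma$. The
exponents in $Z_n$ at $\xi$ and at $\xi\cos t_0+g\sin t_0$ differ by at most
$Ct_0(n^2+|g|^2)$. By independence,
$|\log Z_n(q_{t_0},F,a)-\log Z_n(q,F,a)|\le Ct_0n^2$ for small $t_0$. The theorem
follows. \qed

\begin{proof}[Proof of Corollary \ref{sph}]
Take $d=\ell=1$, $a=c_*$ and $F=\lambda n^{-1}\tr f$. Deleting the diagonal of $W_n$
changes $F$ by $O(n^{-1/2})$, and $S=1$ for signs. For Gaussian entries, $S$ is
independent of $x/\sqrt S$ and tends to $1$ in probability. For small $\lambda$,
$n^2|F(x)-F(x/\sqrt S)|\le aN|S-1|$. Hence
$\log Z_n(\gamma_1,F,a)=\log Ee^{n^2F(x/\sqrt S)}+o(n^2)$, and Theorem \ref{comp}
applies.
\end{proof}

\section{Logarithmic potentials and the rate functions}

Put $U_\mu(z)=\int\log|z-u|\,d\mu(u)$, the negative of the logarithmic potential.
Let $Y$ be a real Gaussian matrix. In the {\it symmetric case} its density is
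proportional to $\exp(-\frac n4\tr Y^2)$ on symmetric matrices. In the {\it general
case} it is proportional to $\exp(-\frac{\kappa n}2\tr YY^T)$ on all matrices. We
use the following large deviation principles, of speed $n^2$ in the weak topology
\cite{bg,hp,bz}. In the symmetric case $\mu_Y$ has the good rate function
\begin{equation}\label{goe}
I_0(\mu)=\frac14\int u^2d\mu-\frac12\Sigma(\mu)-\frac38 .
\end{equation}
In the general case with $\kappa=1$, $\nu_Y$ has twice this rate function on
symmetric measures. In the general case $\mu_Y$ has, on measures invariant under
conjugation, the good rate function
\begin{equation}\label{gin}
I_0(\mu)=\frac\kappa2\int|z|^2d\mu-\frac12\Sigma(\mu)-\frac14\log\kappa-\frac38 .
\end{equation}
Suppose that the law of $Y$ is tilted by $\exp(n^2\int\varphi\,d\mu_Y)$, with
$\varphi$ bounded and continuous. By Varadhan's lemma and strict convexity of the
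energy, $\mu_Y$ then converges to the unique minimizer of
$I_0(\mu)-\int\varphi\,d\mu$. The logarithm of the normalizing constant, divided by
$n^2$, converges to minus the minimum. The same holds for $\nu_Y$.

Minimizers are identified by Frostman's criterion \cite[Chapter I]{st}. Let $V$ be
continuous on a closed set, and let $\mu$ be a probability measure of finite
energy with compact support in that set. If $V-2U_\mu$ equals its minimum over the
set on the support of $\mu$, then $\mu$ minimizes $\int V\,d\mu-\Sigma(\mu)$ among
probability measures on the set.

\subsection{A change of measure}

To a matrix $M$ we attach the array $x_{jk}=\sqrt nM_{jk}$ in the symmetric case,
with $d=\ell=1$ and $\iota=1$. In the general case we attach
$x_{jk}=\sqrt n(M_{jk},M_{kj})$, with $d=\ell=2$ and $\iota$ the exchange of
coordinates. Let $P_n$ be the law of $W_n$ or $X_n$ respectively. Let $\mathbf p$
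and $\gamma$ be the laws of $x_{12}$ under $P_n$ and for $Y$. Write
$\|M\|_2^2=n^{-1}\tr MM^*$.

Let $g$ be a compactly supported $C^6$ function plus a multiple of $\log(1+u^2)$.
We consider the statistics $F(M)=\int g\,d\mu_M$ in the symmetric case, and
$$
F(M)=\mathrm{const}+\iint g\,d\nu_{M-z}\,m(dz)
$$
in the general case, where $m$ is a finite measure of compact support in $\C$.
Call this class $\mathcal F$. Its members are invariant under orthogonal
conjugation, and their first two derivatives are bounded with respect to
$\|\cdot\|_2$. On matrices with zero diagonal they have finite size. This follows
from Remark \ref{HS} and a discretization of $m$, since $\nu_{M-z}$ is the spectral
distribution of the pencil with
$$
A^0=-\begin{pmatrix}0&z\\\bar z&0\end{pmatrix},\qquad
A(u_1,u_2)=\begin{pmatrix}0&u_1\\u_2&0\end{pmatrix}.
$$

Let $q$ be a law with covariance $\Gamma$ such that $\log(dq/d\mathbf p)$ is an
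affine function of $T$. From now on we assume that $|\kappa-1|$, $|\Gamma-I_d|$, and
the size and the two derivative bounds of $F\in\mathcal F$ are below a small
constant depending only on $R$. Let $\G_n$ be the law of $Y$ tilted by $e^{n^2F}$,
and put $\Xi_n=Ee^{n^2F(Y)}$.

The density of $\G_n$ is $e^{-\mathcal V}$ with $n/4\le\nabla^2\mathcal V\le2n$ for
the Hilbert--Schmidt metric. By the Bakry--\'Emery criterion, every $f$ that is
$1$-Lipschitz for this metric satisfies
\begin{equation}\label{herbst}
E_{\G_n}\exp\big(\lambda(f-E_{\G_n}f)\big)\le e^{2\lambda^2/n},\qquad\lambda\in\R.
\end{equation}
By invariance, $E_{\G_n}Y$ is a multiple of the identity. The multiple is small,
because $E_{\G_n}\nabla\mathcal V=0$. Applying (\ref{herbst}) to $u^TYv$, with $u,v$
in a net of the unit sphere, we find an absolute constant $K\ge3$ such that
\begin{equation}\label{K}
\G_n(\|Y\|<K)\to1 .
\end{equation}

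\begin{lemma}\label{transfer}
Suppose that $n^{-2}\log\Xi_n\to F_0-I_0$ and that, in $\G_n$-probability,
$$
F(Y)\to F_0,\qquad n^{-1}\tr Y\to0,\qquad\|Y\|_2^2\to\Gamma_{11},
$$
and in the general case also $n^{-1}\tr Y^2\to\Gamma_{12}$. Put
\begin{equation}\label{I}
I=I_0+\tfrac12D(q|\mathbf p)-\tfrac12D(\gamma_\Gamma|\gamma).
\end{equation}
Then there are probability measures $Q_n$ equivalent to $P_n$ such that:

(1) In $Q_n$-probability, $S\to\Gamma$ and $G-E_{\G_n}G\to0$ for every
$G\in\mathcal F$.

(2) If $Q_n(\mathcal A_n)\to1$, then $P_n(\mathcal A_n)\ge e^{-n^2(I+o(1))}$.

(3) $P_n(|S-\Gamma|\le\delta,\ F\ge F_0-\delta)\le e^{-n^2(I-C_q\delta-o(1))}$ for
every $\delta>0$.
\end{lemma}

\begin{proof}
By (\ref{herbst}), the diagonal entries have variance $O(1/n)$ under $\G_n$, and
their common mean tends to zero. So the diagonal part of $Y$ tends to zero in
$\|\cdot\|_2$, and $S\to\Gamma$, in $\G_n$-probability. Let $Y^\circ$ be $Y$ with its
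diagonal deleted, and take $a=c_*$. We have
$$
\log(d\gamma_\Gamma/d\gamma)=D_0+\langle\theta,T-\Gamma\rangle,\qquad
D_0=D(\gamma_\Gamma|\gamma),\quad|\theta|\le a/2 .
$$
Hence, for $G\in\mathcal F$, $F'=F+\lambda G$ and $a'\in\{a/2,a\}$,
$$
Z_n(\gamma_\Gamma,F',a')=e^{ND_0}E\exp\big(n^2F'(Y^\circ)
+N\langle\theta,S-\Gamma\rangle-a'N|S-\Gamma|\big).
$$
The last two terms in the exponent have a nonpositive sum. Under the untilted law
the diagonal is independent of $Y^\circ$ and tends to zero in $\|\cdot\|_2$, so
$Ee^{n^2F'(Y^\circ)}\le e^{o(n^2)}Ee^{n^2F'(Y)}$. With (\ref{herbst}) this gives
\begin{equation}\label{up}
\log Z_n(\gamma_\Gamma,F',a')\le ND_0+\log\Xi_n
+n^2\big(\lambda E_{\G_n}G+C_G\lambda^2+o(1)\big).
\end{equation}
For $\lambda=0$ there is equality. To see this, restrict the expectation to the
event that the diagonal and $S-\Gamma$ are small, whose $\G_n$-probability tends to
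one. By Theorem \ref{comp}, both statements hold with $q$ in place of
$\gamma_\Gamma$ when $|\lambda|$ is small.

Under $Q_n$, let the array have law proportional to
$e^{n^2F-aN|S-\Gamma|}dq^{\otimes N}$, and let the diagonal be independent of it and
distributed as under $P_n$. This diagonal changes each statistic by $O(n^{-1/2})$.
We have just shown that
\begin{align*}
E_{Q_n}e^{aN|S-\Gamma|/2}&=e^{o(n^2)},\\
E_{Q_n}e^{\lambda n^2(G-E_{\G_n}G)}&\le e^{n^2(C_G\lambda^2+o(1))}.
\end{align*}
Markov's inequality gives (1). In particular $F\to F_0$ in $Q_n$-probability.
Finally, uniformly on the support of $P_n$,
$$
n^{-2}\log(dQ_n/dP_n)=I+F-F_0+O(|S-\Gamma|)+o(1),
$$
and this gives (2) and (3).
\end{proof}

\subsection{Proof of Theorem \ref{wig}}

Put $k(u,v)=(u-v)/(\Phi(u)-\Phi(v))$, so that $\|k-1\|_{C^6}=O(\e)$. For $|u|<2$,
$$
U_\mu'(\Phi(u))=\mathrm{p.v.}\int\frac{k(u,v)}{u-v}\,d\sigma(v)
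=\frac u2k(u,u)+\int\frac{k(u,v)-k(u,u)}{u-v}\,d\sigma(v).
$$
So $x-2U_\mu'(x)$ is $O(\e)$ in $C^5$ on the support of $\mu$. It agrees there with
$f'$ for some $f$ supported in $[-3,3]$ with $\|f\|_{C^6}=O(\e)$. The function
$x^2/2-f-2U_\mu$ is $C^1$ on $\R$ and constant on the support of $\mu$. It is convex
on each of the two remaining half-lines. By Frostman's criterion, $\mu$ minimizes
$I_0(\mu)-\frac12\int f\,d\mu$, with $I_0$ as in (\ref{goe}).

In the symmetric case take $F(M)=\frac12\int f\,d\mu_M$, $q=p_\beta$ and $\Gamma=s$.
Under $\G_n$ we have $\mu_Y\to\mu$, and the moments converge by (\ref{K}). So Lemma
\ref{transfer} applies with $F_0=\frac12\int f\,d\mu$ and $I_0=I_0(\mu)$. Since
$D(\gamma_s|\gamma_1)=(s-1-\log s)/2$, the number (\ref{I}) is (\ref{ratewig}). Part
(3) of the lemma gives the upper bound for $P(d_2(\mu_{W_n},\mu)<\delta)$. By part
(1), under $Q_n$ the spectral distribution converges to $\mu$ together with its
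second moment, and hence in $d_2$. Part (2) now gives the lower bound.

If $\mu$ is symmetric, choose $f$ even. In the general case take $\kappa=1$,
$F(M)=\int f\,d\nu_M$ and $q=p_\beta\otimes p_\beta$. The same argument gives the rate
$2I$, once $n^{-1}\tr M^2$ is controlled. For this, multiply the rows of $M$ by
independent uniform signs. This preserves $\nu_M$, $P_n$ and $\G_n$. Given $M$, the
new value of $n^{-1}\tr M^2$ has mean $n^{-1}\sum_jM_{jj}^2$ and variance at most
$2n^{-2}\sum_{j,k}M_{jk}^2M_{kj}^2$. Both tend to zero uniformly on the support of
$P_n$. So adding the condition $|n^{-1}\tr M^2|\le\delta$ to an event about $\nu_M$
changes its $P_n$-probability by a factor $1-o(1)$, and part (3) applies. Under
$\G_n$ the matrix is centered. By (\ref{herbst}) and (\ref{K}), the same mean and
variance tend to zero in probability, as does $n^{-1}\tr Y$. This verifies the
hypotheses of Lemma \ref{transfer}. \qed

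\subsection{Proof of Theorem \ref{circ}}

We are in the general case, with $\kappa=\pi/|\Omega|$. Lemma \ref{transfer}
controls only singular values, so we need an estimate for the small ones. For a
scaled sign matrix $X$ and $0<\delta<1/2$, let $X^\delta$ be obtained by changing
the sign of each entry independently with probability $\delta$. This is a discrete
substitute for \'Sniady's Gaussian regularization \cite{sn}.

\begin{lemma}\label{small}
Fix $z\in\C$ and $\delta$. Let $M=Y-z$ with $Y\sim\G_n$ and $\vartheta=1$, or let
$M=X^\delta-z$ and $\vartheta=\sqrt\delta$. With probability tending to one,
uniformly in $X$,
$$
s_n(M)\ge n^{-4},\qquad s_{n-k}(M)\ge c\vartheta k/n\quad(\sqrt n\le k<n),
$$
where $c>0$ is an absolute constant.
\end{lemma}

\begin{proof}
We use \cite[Lemma A.1]{bc}. It implies that if $\mathbf X$ has independent,
uniformly bounded entries with variances bounded below, then for any deterministic
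complex $\mathbf A$, all $s\ge1$, $0<t\le1$ and large $n$,
$$
P\big(s_n(\mathbf X+\mathbf A)\le tn^{-1/2},\ \|\mathbf X+\mathbf A\|\le s\big)
\le C\sqrt{\log(Cs)}\,(ts^2+n^{-1/2}),
$$
where $C$ depends only on the two bounds. Taking $s=2n$ and $t=n^{-3}$ gives the
first assertion for $X^\delta$.

Under $\G_n$, a row conditioned on the other rows is log-concave and satisfies
(\ref{herbst}). Its covariance is at least $(2n)^{-1}I$, by the Cram\'er--Rao
inequality. So the real or the imaginary part of its inner product with a given
complex unit vector is log-concave with variance at least $1/(4n)$, and has density
$O(\sqrt n)$. Hence, with probability $1-O(n^{-1/2})$, each row of $M$ is at distance
at least $n^{-2}$ from the span of the others. On that event $s_n(M)\ge n^{-5/2}$.

For the second assertion we follow \cite{tv}. Let $M'$ consist of the first
$n-\lceil k/2\rceil$ rows of $M$, and let $r_j$ be the distance from row $j$ of $M'$
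to the span of its other rows. In both cases the conditional covariance of a row
gives $E(r_j^2\,|\,\text{other rows})\ge c\vartheta^2k/n$. By (\ref{herbst}), or by
Talagrand's inequality for convex Lipschitz functions, $r_j^2\ge c'\vartheta^2k/n$
outside an event of probability $Ce^{-c'\vartheta^2k}$. Take a union bound over $j$
and $k$. The identity $\sum_js_j(M')^{-2}=\sum_jr_j^{-2}$ then gives
$$
\frac k2s_{n-k}(M')^{-2}\le\frac{Cn^2}{\vartheta^2k},
$$
and $s_{n-k}(M)\ge s_{n-k}(M')$.
\end{proof}

{\it Step 1. An external field for $\Omega$.} The construction is the usual one by
the Schwarz function; compare \cite{ef}. Put $\varrho=K+1$. As $\e\to0$, $\psi$ tends
to the identity uniformly on compact subsets of $\C\setminus\{0\}$, and it is
univalent on $|w|\ge1/2$. So $h(z)=\psi(1/\psi^{-1}(z))$ is holomorphic for
$3/4\le|z|\le3\varrho$ and close to $1/z$ there. It equals $\bar z$ on
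$\partial\Omega$. Split its Laurent series as $h_++h_-$, where $h_-$ contains the
negative powers. Then $h_+$ has real coefficients and is uniformly small on
$|z|\le2\varrho$.

The function equal to $\bar z-h_+$ in $\Omega$ and to $h_-$ outside is continuous and
vanishes at infinity. Its $\bar\partial$-derivative is $1_\Omega$. By Liouville's
theorem, $\kappa$ times this function is $2\partial U_\mu=\int(z-u)^{-1}d\mu(u)$.
Define $f=\sum_{k\ge1}f_kz^k$ by $f'=2\kappa h_+$, and put
$\mathcal U=\kappa|z|^2-\Re f-2U_\mu$. Then
\begin{equation}\label{EL}
\partial\mathcal U=0\ \text{ in }\Omega,\qquad
\partial\mathcal U=\kappa(\bar z-h)\ \text{ outside }\Omega .
\end{equation}
For $1<t\le2K$ it follows that
$$
\frac d{dt}\mathcal U(\psi(te^{i\phi}))
=2\kappa\Re\Big(\psi'(te^{i\phi})\int_{1/t}^t\psi'(ue^{-i\phi})\,du\Big)>0,
$$
since $\psi'$ is close to $1$. By Frostman's criterion, $\mu$ minimizes
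$I_0(\mu)-\frac12\int\Re f\,d\mu$ among measures on $\{|z|\le K\}$, with $I_0$ as in
(\ref{gin}).

{\it Step 2. The field as a statistic of singular values.} Put
$m_k=-k\varrho^kf_k$ and $m_0=\sum_{k\ge1}|m_k|$. Let $m$ be the nonnegative measure
$\sum_{k\ge0}m_k\cos(k\phi)\,d\phi/2\pi$ on the circle $z=\varrho e^{i\phi}$. Its mass
tends to zero with $\e$. Expanding the logarithm shows that
$$
\varphi(\lambda)=\int\log\frac{|\lambda-z|}\varrho\,m(dz)
$$
is Lipschitz, bounded below, and equal to $\frac12\Re f(\lambda)$ for
$|\lambda|\le\varrho$. Choose a smooth even $g(u)\ge\log|u|$ which equals $\log|u|$
for $1\le|u|\le2K+1$ and $\frac12\log(1+u^2)$ for large $|u|$. Put
$$
F(M)=\int\Big(\int g\,d\nu_{M-z}-\log\varrho\Big)m(dz).
$$
This belongs to $\mathcal F$ and satisfies our smallness assumption if $\e$ is
small. Since $U_{\mu_M}(z)=\int\log|u|\,d\nu_{M-z}(u)$,
\begin{equation}\label{dom}
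F(M)\ge\int\varphi\,d\mu_M,\qquad\text{with equality if }\|M\|\le K .
\end{equation}

{\it Step 3. The Gaussian matrix and the upper bound.} Let $\varphi_1$ be $\varphi$
truncated from above at its maximum on $\{|z|\le K\}$. By (\ref{dom}) and (\ref{K}),
tilting $Y$ by $\exp(n^2\int\varphi_1d\mu_Y)$ gives a law at total variation distance
$o(1)$ from $\G_n$, with normalizing constant $(1+o(1))\Xi_n$. The corresponding
minimizer is supported in $\{|z|\le K\}$ by (\ref{K}), so it is $\mu$ by Step 1.
Thus, with $F_0=\int\varphi\,d\mu$,
$$
\mu_Y\to\mu\ \text{ and }\ F(Y)\to F_0\ \text{ under }\G_n,\qquad
n^{-2}\log\Xi_n\to F_0-I_0(\mu).
$$
In particular $n^{-1}\tr Y\to0$ and $n^{-1}\tr Y^2\to\tau$.

To find $\|Y\|_2^2$, use the identity $E_{\G_n}\langle\nabla\mathcal V,Y\rangle=n^2$.
By (\ref{dom}) it gives
$$
\kappa E_{\G_n}\|Y\|_2^2=1+E_{\G_n}\frac d{dt}F(tY)\Big|_{t=1}
\longrightarrow1+\frac12\Re\int zf'(z)\,d\mu .
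$$
Multiply the first equation of (\ref{EL}) by $z$ and integrate against $\mu$. As
$\iint z(z-u)^{-1}d\mu\,d\mu=1/2$, we get
$\frac12\int zf'\,d\mu=\kappa\int|z|^2d\mu-\frac12$. By (\ref{herbst}) and
(\ref{norm}),
$$
\|Y\|_2^2\to\int|z|^2d\mu+\frac1{2\kappa}=1 .
$$

So Lemma \ref{transfer} applies to the law $q(u_1,u_2)=(1+\tau u_1u_2)/4$ on
$\{-1,1\}^2$. For this law
\begin{align*}
D(q|\mathbf p)&=\tfrac12\big\{(1+\tau)\log(1+\tau)+(1-\tau)\log(1-\tau)\big\},\\
D(\gamma_\Gamma|\gamma)&=\kappa-1-\log\kappa-\tfrac12\log(1-\tau^2).
\end{align*}
By (\ref{gin}) and (\ref{norm}), the number (\ref{I}) is (\ref{ratecirc}). If
$d_2(\mu_{X_n},\mu)<\delta<1$, then $|n^{-1}\tr X_n^2-\tau|\le C\delta$, and so
$|S-\Gamma|\le C\delta+o(1)$. Also $F(X_n)\ge F_0-C\delta$ by (\ref{dom}). Lemma
\ref{transfer}(3) gives the upper bound.

{\it Step 4. The lower bound.} Let $X\sim Q_n$ and $Y\sim\G_n$ be independent, and
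fix $z$. By Lemma \ref{transfer}(1), $\nu_{X-z}-\nu_{Y-z}$ tends to zero in
probability on smooth compactly supported functions. The second moments are bounded
in probability, so
$$
\frac1n\sum_j|s_j(X-z)-s_j(Y-z)|\to0
$$
in probability. Fix a small $\delta$. The next three estimates hold with probability
tending to one, with absolute constants. First, the Hoffman--Wielandt inequality and
$\|X^\delta-X\|_2^2\to4\delta$ give
\begin{equation}\label{close}
\frac1n\sum_j|s_j(X^\delta-z)-s_j(Y-z)|\le3\sqrt\delta .
\end{equation}
Second, put $u=\delta^{1/4}$. By Lemma \ref{small} for $Y$ and by (\ref{close}), at
most $Cun$ singular values of either matrix are below $u$. By Lemma \ref{small} for
both matrices, raising these to $u$ changes $n^{-1}\sum_j\log s_j$ by at most
$Cu\log(1/\delta)$. Third, $\log\max(s,u)$ is $u^{-1}$-Lipschitz in $s$, so
(\ref{close}) yields
$$
|U_{\mu_{X^\delta}}(z)-U_{\mu_Y}(z)|\le C\delta^{1/4}\log(1/\delta).
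$$

The expected second moments of $\mu_{X^\delta}$ and $\mu_Y$ are bounded. So the
$L^2$ norms of their potentials on any fixed disk are bounded in mean square. We may
therefore integrate the last estimate against $\Delta\zeta$, for
$\zeta\in C_c^\infty(\C)$, and obtain
$$
\limsup_nE\Big|\int\zeta\,d\mu_{X^\delta}-\int\zeta\,d\mu\Big|
\le C_\zeta\,\delta^{1/4}\log(1/\delta).
$$
Choose $\delta_n\to0$ slowly enough and put $X'=X^{\delta_n}$. Then $\mu_{X'}\to\mu$
weakly in probability.

This convergence holds in $d_2$ as well. Indeed, $\|X\|_2^2=1$, while
$n^{-1}\sum_j\min(s_j(X),K)^2\to1$ by comparison with $Y$. Hence
$n^{-1}\sum_j(s_j(X)-K)_+^2\to0$. The same holds for $X'$, since $\|X'-X\|_2\to0$.
Weyl's inequality
$$
\sum_j(|\lambda_j(X')|-K)_+^2\le\sum_j(s_j(X')-K)_+^2
$$
then gives the required uniform integrability.

Now fix $\eta>0$. Let $\mathcal B_n$ be the set of scaled sign matrices $M$ with
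$d_2(\mu_M,\mu)<\eta$. Let $\mathcal A_n$ be the set of those that differ from a
member of $\mathcal B_n$ in at most $2\delta_nn^2$ entries. We have shown that
$Q_n(\mathcal A_n)\to1$, so $P_n(\mathcal A_n)\ge e^{-n^2(I+o(1))}$ by Lemma
\ref{transfer}(2). A Hamming ball of radius $2\delta_nn^2$ contains $e^{o(n^2)}$
matrices, and $P_n$ is uniform. Therefore $P_n(\mathcal B_n)\ge e^{-n^2(I+o(1))}$,
and Theorem \ref{circ} is proved. \qed

\end{document}
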